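\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm,hyperref}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}^{n}}
\newcommand{\HHI}{\mathbf{H}^{\infty}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fhi}{\varphi}
\newcommand{\sk}{\operatorname{sk}}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}[section]
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{imain}{Theorem}
\renewcommand{\theimain}{\Alph{imain}}
\newtheorem{icor}[imain]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[main]{Definition}

\title{Exotic deformations of almost hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
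We prove that a Hadamard manifold whose curvature is close enough to $-1$, in terms of its dimension alone, embeds quasi-isometrically into the infinite-dimensional real hyperbolic space, equivariantly for its whole isometry group. Hence sufficiently pinched negatively curved manifolds have a-T-menable fundamental groups, and property~(T) cannot occur among them except for the trivial group.

The reason is that the exotic representations of Monod and Py survive a perturbation of the metric. The same method yields the lifting property for the full $C^*$-algebra of every discrete subgroup of $\mathbf{PO}(1,n)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The fundamental group of a complete manifold of curvature $-1$ has the Haagerup property: it acts properly by affine isometries on a Hilbert space. In contrast, closed quaternionic hyperbolic manifolds of dimension at least $8$ have curvature in $[-4,-1]$ and Kazhdan fundamental groups. It is a folklore problem to decide whether tight enough pinching excludes property~(T). We show that it does, in each dimension.

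\begin{imain}\label{thm:short}
For every $n\ge2$ there is $\epsilon_n>0$ such that the fundamental group of any complete Riemannian $n$-manifold with sectional curvature in $[-1-\epsilon_n,-1]$ has the Haagerup property. In particular, it has property~{\upshape(T)} only if it is trivial.

If the manifold is closed, then this group acts convex cocompactly on the infinite-dimensional real hyperbolic space $\HHI$.
\end{imain}

No bound on the volume, the diameter or the injectivity radius is assumed. Our constant does depend on $n$; we do not decide whether strict quarter-pinching is enough.

\subsection{Context}
We refer to~\cite{BHV,CCJJV} for property~(T) and the Haagerup property. Both $\HHI$ and a-T-menability are discussed by Gromov in~\cite{Gr93}.

If $n\ge4$ and the pinching is allowed to depend on the volume, then a closed pinched manifold carries a hyperbolic metric~\cite{Gr78}. Gromov and Thurston~\cite{GT} showed that this fails without such a dependence, and Ontaneda~\cite{Ont} produced many more almost hyperbolic manifolds. For such examples the Haagerup property is obtained by cubulation, using hypersurfaces which come with the construction~\cite{Gir,LR}. For $n\ge4$, we know of no earlier result excluding property~(T) on the basis of the pinching alone.

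The Gromov--Thurston examples say that the standard representation of $\Isom(\HH)$ on $\R^{1,n}$ is unstable: a manifold can be locally very close to $\HH$ without carrying a corresponding flat bundle. Monod and Py~\cite{MP}, after Delzant and Py~\cite{DP} for $n=2$, studied a deformation $\varrho_t$, $0<t<1$, of that representation. It is a part of the spherical principal series which preserves a form of index one, and thus acts on $\HHI$. Translation lengths are multiplied by $t$, and the convex hull of an orbit is locally compact. Our main point is the following.

\smallskip
\begin{center}
\itshape The exotic representations are stable, although the standard one is not.
\end{center}
\smallskip

Deformations of convex cocompact actions on $\HHI$ have been studied by Xu~\cite{Xu} and Duchesne--Simon~\cite{DS}. In our situation there is no action to deform to begin with.

\subsection{Results}
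The precise form of Theorem~\ref{thm:short} involves no group in its hypothesis.

\begin{imain}\label{thm:main}
Given $n\ge 2$ and $0<\beta<t<1$, there are $\epsilon,D>0$ with the following property. Let $X$ be a Hadamard $n$-manifold with sectional curvature in $[-1-\epsilon,-1]$. Then $\Isom(X)$ has a continuous isometric action on $\HHI$, and there is a continuous equivariant map $f\colon X\to\HHI$ such that:
\begin{enumerate}
\item $\big|d(f(x),f(y))-t\,d(x,y)\big|\le\beta\, d(x,y)+D$ for all $x,y\in X$;
\item the closed convex hull of $f(X)$ is a proper metric space, contained in a bounded neighborhood of $f(X)$.
\end{enumerate}
\end{imain}

\begin{icor}\label{cor:T}
For $X$ as above, the locally compact group $\Isom(X)$ has the Haagerup property. Every continuous isometric action of a Kazhdan group on $X$ has a fixed point.
\end{icor}

The difficulty lies in the equivariance: without it, the Bonk--Schramm theorem~\cite{BS} embeds a rescaling of $X$ in a finite-dimensional hyperbolic space. With it, infinitely many dimensions are needed. Indeed, for every $\epsilon>0$ and $n\ge4$, Kapovich~\cite{Kap} constructed such an $X$ with a finitely generated discrete group of isometries having unbounded torsion. By Selberg's lemma, this group acts properly on no finite-dimensional hyperbolic space.

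\medskip
The stability result also applies to the unitary side $t<0$ of the same family. There it has a consequence for operator algebras.

\begin{imain}\label{thm:LP}
For every $n\geq 2$ and every discrete subgroup $\Gamma<\Isom(\HH)$, the full $C^*$-algebra $C^*(\Gamma)$ has the lifting property.
\end{imain}

The lifting property for free groups is due to Kirchberg~\cite{Kir}. Fournier-Facio and Willett~\cite{FW} obtained the local lifting property for $3$-manifold groups, among others. We are not aware of an earlier result for closed hyperbolic manifolds of dimension at least $4$. The Haagerup property alone does not suffice, by a theorem of Ioana~\cite{Ioa}.

\medskip
The proof transplants $\varrho_t$ to an almost flat connection over $X$ and removes the curvature by successive corrections. This scheme is familiar from pinching theorems~\cite{MR} and from the stability of approximate representations~\cite{Kaz,DGLT}. We also borrow the comparison of the principal series with its tempered member modulo compact operators, as in~\cite{Kas,PS}, and the language of asymptotic morphisms~\cite{CH}. The new step is the solution of the linearized equation \emph{in operator norm}. We view an operator as a kernel in two boundary points $\xi,\eta$ and, for each pair, push $\HH$ towards the geodesic joining them. This contracts areas, and a square function estimate shows that the gain is not lost when the pieces are summed.

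Section~\ref{sec:model} contains the estimates on $\HH$, and Section~\ref{sec:flat} the flattening theorem. Theorems~\ref{thm:short} and~\ref{thm:main} and Corollary~\ref{cor:T} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:LP} in Section~\ref{sec:LP}.

\section{The principal series and estimates on the hyperbolic space}\label{sec:model}

We realize $\HH$ as the upper unit hyperboloid of the form $[x,y]=x_0y_0-x_1y_1-\dots-x_ny_n$. Put $m=n-1$, $G=\Isom(\HH)$ and $o=(1,0)$, and let $K=\mathrm O(n)$ be the stabilizer of $o$. We write $g_w$ for the transvection along $[o,w]$ taking $o$ to $w$. The boundary is the unit sphere $S\subset\R^n$ with its probability measure, and $\xi\in S$ is identified with the isotropic vector $(1,\xi)$. For a function $a$ on $S$ or on $S\times S$ we put $ga=a\circ g^{-1}$.

\subsection{Preliminaries from representation theory}
For $b\in\R$ let
$$\pi_b(g)f(\xi)=\Big(\frac{[\xi,o]}{[\xi,go]}\Big)^{b}f(g^{-1}\xi).$$
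The fraction is the conformal factor of $g^{-1}$, so $\upsilon:=\pi_{m/2}$ is unitary on $L^2(S)$. In this section $t$ ranges over a compact subset of $[-m/2,0)\cup(0,1)$, constants are uniform in $t$, and $s=t+m/2\ge0$. Define
$$\lambda_k=\prod_{j=0}^{k-1}\frac{j-t}{j+t+m}\qquad(k\ge0).$$
We use the following classical fact; see~\cite{JW} and~\cite[\S3]{MP}. \emph{The operator which multiplies spherical harmonics of degree $k$ by $\lambda_k$ intertwines $\pi_{m+t}$ with $\pi_{-t}$.} Since these two representations are dual, $\pi_{-t}$ preserves the form $\sum_k\lambda_k^{-1}\|f_k\|^2$, where $f_k$ is the component of degree $k$.

By Stirling's formula, $|\lambda_k|=C_t\,k^{-2s}(1+O(1/k))$ with $C_t>0$ continuous in $t$. Thus multiplying $f_k$ by $|\lambda_k|^{-1/2}$ defines an isomorphism $T$ from the Sobolev space $H^s(S)$ onto $L^2(S)$. On $L^2(S)$ we consider
$$\varrho(g)=T\pi_{-t}(g)T^{-1},\qquad c(g)=\varrho(g)\upsilon(g)^{-1},\qquad M(a)=TaT^{-1},$$
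where $a\in C^\infty(S)$ acts by multiplication. Note that $\|M(a)\|\le C\|a\|_{C^n}$. Let $J$ multiply $f_k$ by the sign of $\lambda_k$. For $t<0$ we have $J=1$. For $t>0$, the operator $J$ is $1$ on the constants and $-1$ on their orthogonal, and $\varrho$ is the exotic representation $\varrho_t$. In both cases
\begin{equation}\label{eq:rho}
\varrho(g)J\varrho(g)^*=J,\qquad \varrho(g)M(a)=M(ga)\varrho(g).
\end{equation}
For $r=d(o,go)$ we have
$$\langle\varrho(g)\one,\one\rangle=I_t(r):=\int_S(\cosh r-\xi_1\sinh r)^t\,d\xi .$$
Looking at the hemisphere $\xi_1\le0$ for the lower bound, we get
\begin{equation}\label{eq:I}
\tfrac14e^{tr}\le I_t(r)\le e^{tr}\qquad(0<t<1).
\end{equation}

\begin{lemma}\label{lem:compact}
The operators $c(g)-1$ and $M(a)-a$ are compact, and vanish for $t=-m/2$. They are norm-continuous in $(t,g)$ and in $t$ respectively.
\end{lemma}

\begin{proof}
For $t=-m/2$ we have $T=1$ and $\varrho=\upsilon$. In general, let $\Lambda=(1+\Delta)^{s/2}$, a pseudodifferential operator with principal symbol $|\zeta|^s$ (see~\cite{Shu} for the calculus). If $j$ is the conformal factor of $g^{-1}$, then $\pi_{-t}(g)=j^{-s}\upsilon(g)$, and $\upsilon(g)\Lambda^{-1}\upsilon(g)^{-1}$ has principal symbol $j^s|\zeta|^{-s}$. Therefore
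$$\Lambda\pi_{-t}(g)\Lambda^{-1}\upsilon(g)^{-1}-1\qquad\text{and}\qquad\Lambda a\Lambda^{-1}-a$$
have order $-1$, with symbol estimates locally uniform in $(t,g)$. Now $T$ is a scalar multiple of $\Lambda$ times a diagonal operator with entries $1+O(1/k)$. Hence $c(g)-1$, $M(a)-a$ and their adjoints are bounded from $L^2$ to $H^1$, locally uniformly. They are thus locally uniform norm limits of their compressions to harmonics of bounded degree. These compressions are continuous in the parameters.
\end{proof}

\subsection{A square function estimate}
Fix a smooth function $\chi\colon\R\to[0,1]$ which vanishes below $1/500$ and equals $1$ above $1/250$. For $w\in\HH$ set
$$\chi_w=\chi\circ q_w,\qquad q_w(\xi)=\frac{[\xi,o]}{[\xi,w]\,[o,w]}.$$
This is a smooth cutoff for the shadow of $w$ seen from $o$.

\begin{lemma}\label{lem:row}
There is $C$ such that for all $R\ge1$,
$$\Big\|\int_{B(o,R)}M(\chi_w)\varrho(g_w)\varrho(g_w)^*M(\chi_w)^*\,dw\Big\|\le CR.$$
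\end{lemma}

\begin{proof}
Let $D_j=\{w: j\le d(o,w)<j+1\}$. It suffices to bound, uniformly in $j$, the operator
$$L^2(D_j;H^s)\longrightarrow H^s,\qquad (f_w)\longmapsto\int_{D_j}\chi_w\,\pi_{-t}(g_w)f_w\,dw.$$
We may assume $j\ge4$. Write $w=(\cosh r,\,\omega\sinh r)$ with $\omega\in S$. Then $q_w(g_w\xi)=1+\langle\xi,\omega\rangle\tanh r$, and
$$\chi_w\,\pi_{-t}(g_w)f=(\cosh r)^{-t}\,(a_wf)\circ g_w^{-1},\qquad a_w=(\chi_w\,q_w^{-t})\circ g_w.$$
The functions $a_w$ are bounded in every $C^k$, and vanish in a cap of fixed radius around $-\omega$. In stereographic coordinates centered at $\omega$, the map $g_w^{-1}$ is the dilation by $e^r$. Thus $(a_wf)\circ g_w^{-1}$ is supported within distance $Ce^{-j}$ of $\omega$, and for each integer $k\ge0$,
$$\|(a_wf)\circ g_w^{-1}\|_{H^k}\le C_k\,e^{j(k-m/2)}\|f\|_{H^k}.$$
The set of $w\in D_j$ for which this support contains a given point has bounded volume. Applying the Cauchy--Schwarz inequality pointwise to each derivative, we see that
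$$(f_w)\longmapsto\int_{D_j}(a_wf_w)\circ g_w^{-1}\,dw$$
has norm at most $C_k'e^{j(k-m/2)}$ from $L^2(D_j;H^k)$ to $H^k$. By interpolation its norm for the exponent $s$ is at most $Ce^{jt}$. The factor $(\cosh r)^{-t}\le Ce^{-jt}$ compensates for this.
\end{proof}

\subsection{Pushing triangles towards a geodesic}
Let $0<h\le1/2$. For $\xi,\eta\in S$ and $x\in\HH$ define
$$U=hx+\frac{1-h}2\Big(\frac{\xi}{[\xi,x]}+\frac{\eta}{[\eta,x]}\Big),\qquad \ell=\sqrt{[U,U]},\qquad \Phi_{\xi\eta}(x)=U/\ell .$$
We have $[U,x]=1$ and $h\le\ell^2\le1$. So $\Phi$ is smooth in $(\xi,\eta,x)$, including where $\xi=\eta$. It is $G$-equivariant, and $\cosh d(x,\Phi_{\xi\eta}(x))=1/\ell\le h^{-1/2}$.

\begin{lemma}\label{lem:Phi}
\
\begin{enumerate}
\item The map $\Phi_{\xi\eta}$ multiplies areas by at most $3\sqrt h$.
\item If $d(\Phi_{\xi\eta}(x),w)\le1$, then $[\xi,x]\ge[\xi,w][w,x]/30$, and likewise for $\eta$.
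\item Let $\dot x$ be a unit tangent vector at $x$. Wherever $d(\Phi_{\xi\eta}(x),o)\le1$, each derivative in $(\xi,\eta)$ of $\Phi_{\xi\eta}(x)$ and of $D\Phi_{\xi\eta}(\dot x)$ is bounded independently of $h$, $x$ and $\dot x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may take $x=o$. The vectors $a=(\xi+\eta)/2$ and $b=(\xi-\eta)/2$ of $\R^n$ are orthogonal, with $|a|^2+|b|^2=1$. By continuity we may assume both are non-zero. We have $U=(1,(1-h)a)$, $\ell^2=1-(1-h)^2|a|^2$, and
$$DU(\dot x)=h(0,\dot x)+(1-h)\big(\langle a,\dot x\rangle(1,a)+\langle b,\dot x\rangle(0,b)\big).$$
The vector $\ell\, D\Phi(\dot x)$ is the component of $DU(\dot x)$ orthogonal to $U$. Vectors orthogonal to $a$ and $b$ are scaled by $h/\ell$. The direction $b$ is scaled by $(1-(1-h)|a|^2)/\ell\le\ell$. For $\dot x=a/|a|$ we have $DU(\dot x)=|a|U+h(-|a|,\dot x)$, whose component orthogonal to $U$ has squared length
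$$h^2\big((2-h)^2|a|^2/\ell^2+|b|^2\big)\le5h^2/\ell^2.$$
So this direction is scaled by at most $3h/\ell^2$. The images of these directions are orthogonal. The product of any two singular values is therefore at most $3h/\ell\le3\sqrt h$.

(2) and (3). We may take $w=o$. Put $\mu=[o,x]$ and $\hat x=x/\mu$. By the triangle inequality, $e^{-1}\le\mu\ell\le e$, whence $[\mu U,o]\le e^2$. On the other hand,
$$\mu U=h\mu^2\hat x+\frac{1-h}2\Big(\frac{\xi}{[\xi,\hat x]}+\frac{\eta}{[\eta,\hat x]}\Big),$$
and each term has positive first coordinate. Thus $h\mu^2\le e^2$ and $[\xi,\hat x],[\eta,\hat x]\ge1/(4e^2)>1/30$, which proves~(2).

The vector $\dot x/\mu$ has Euclidean norm at most $\sqrt2$. Both $\mu U$ and $\mu\,DU(\dot x)$ are fixed rational functions of $(h,h\mu^2,\hat x,\dot x/\mu,\xi,\eta)$. These variables stay in a compact set on which the denominators do not vanish and $[\mu U,\mu U]\ge e^{-2}$. Since $\Phi$ and $D\Phi(\dot x)$ are smooth functions of $\mu U$ and $\mu\,DU(\dot x)$, this proves~(3).
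\end{proof}

Fix a smooth function $\kappa_0\ge0$, constant near $0$ and vanishing beyond $1/10$, such that $\kappa_u(p)=\kappa_0(d(p,u))$ has integral $1$. Put $R_h=2+\operatorname{arccosh}(h^{-1/2})$.

\begin{prop}\label{prop:kernels}
There are functions $F_{yz}(u,v)$ and $F_{xyz}(w,u,v)$ in $C^\infty(S\times S)$, depending smoothly and $G$-equivariantly on the indicated points of $\HH$, such that for $x,y,z\in B(o,1)$:
\begin{enumerate}
\item they vanish unless the points in parentheses lie in $B(o,R_h)$ and within $1/5$ of each other;
\item $\int F_{yz}(u,v)\,du=\kappa_v(z)-\kappa_v(y)$ and $\int F_{yz}(u,v)\,dv=0$;
\item $\int F_{xyz}\,dw=F_{xy}+F_{yz}-F_{xz}$ and $\int F_{xyz}\,du=\int F_{xyz}\,dv=0$;
\item $F=F_{xyz}(w,u,v)$ satisfies $F=(\chi_w\otimes\chi_w)F$. Moreover $\|g^{-1}F\|_{C^N}\le C_Nh^{1/4}$ whenever $go=w$, with $C_N$ depending only on $n$ and $N$.
\end{enumerate}
\end{prop}

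\begin{proof}
Geodesic simplices are parametrized by normalizing convex combinations in $\R^{n+1}$. Let $\gamma_{yz}^{\xi\eta}$ be the path which follows the segment from $y$ to $\Phi_{\xi\eta}(y)$, then the image $\Phi_{\xi\eta}([y,z])$, then the segment from $\Phi_{\xi\eta}(z)$ to $z$. Let $\Delta$ be the geodesic triangle $xyz$. Define
\begin{align*}
F_{yz}(u,v)(\xi,\eta)&=\int_{\gamma_{yz}^{\xi\eta}}\kappa_u\,d\kappa_v,\\
F_{xyz}(w,u,v)(\xi,\eta)&=\int_\Delta\Phi_{\xi\eta}^*(\kappa_w\,d\kappa_u\wedge d\kappa_v).
\end{align*}
Point (1) is clear. Points (2) and (3) follow from $\int\kappa_u\,du=1$ and from Stokes' formula, because $\gamma_{xy}+\gamma_{yz}-\gamma_{xz}=\Phi(\partial\Delta)$.

If $F(\xi,\eta)\ne0$, then some $p\in\Delta\subset B(o,1)$ has $d(\Phi_{\xi\eta}(p),w)\le1$. Lemma~\ref{lem:Phi}(2) gives $q_w(\xi),q_w(\eta)\ge1/(30e^2)>1/250$. This proves the first half of~(4). Next, $g^{-1}F$ is given by the same integral over $g^{-1}\Delta$, with $w$ replaced by $o$. This triangle has area at most $\pi$. By Lemma~\ref{lem:Phi}(1) and~(3), we have $\|g^{-1}F\|_{C^0}\le C\sqrt h$, and $\|g^{-1}F\|_{C^{2N}}$ is bounded independently of $h$. We conclude with the interpolation inequality $\|\cdot\|_{C^N}^2\le C\|\cdot\|_{C^0}\|\cdot\|_{C^{2N}}$.
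\end{proof}

\section{Flattening almost flat connections}\label{sec:flat}

We fix a sequence of Hadamard $n$-manifolds $X_\nu$ with curvature in $[-1-\epsilon_\nu,-1]$, where $\epsilon_\nu\to0$, and usually omit the index $\nu$. The symbol $o(1)$ denotes a quantity whose norm tends to $0$ as $\nu\to\infty$. The convergence is uniform over points of $X$ at bounded distance from each other, over frames at these points, and over auxiliary parameters in compact sets. Constants in $O(\cdot)$ are independent of $\nu$.

\subsection{Models and their realizations}
A \emph{frame} at $x\in X$ is a linear isometry $\fhi\colon\R^n=T_o\HH\to T_xX$. It gives a chart $\exp_\fhi=\exp_x\circ\,\fhi\circ\exp_o^{-1}\colon\HH\to X$. By Rauch's theorem, this chart does not decrease distances and is $(1+o(1))$-bi-Lipschitz on each fixed ball around $o$.

Let $\fhi,\psi$ be frames at $x,y$. Among the $g\in G$ with $\exp_\fhi(go)=y$, choose $g=g(\fhi,\psi)$ uniformly closest to $\exp_\fhi^{-1}\exp_\psi$ on $B(o,1)$. When $d(x,y)$ stays bounded, the maps $\exp_\fhi^{-1}\exp_\psi$ subconverge to isometries by the Arzel\`a--Ascoli theorem. Hence
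\begin{equation}\label{eq:charts}
d\big(\exp_\fhi^{-1}\exp_\psi(u),\,gu\big)=o(1)\quad\text{on each fixed ball}.
\end{equation}

An \emph{algebra} will be a unital norm-closed $*$-algebra of operators on a real or complex Hilbert space.

\begin{defi}
A \emph{model} is an algebra $\sA$ with a continuous $G$-action $\alpha$ by automorphisms, a self-adjoint involution $J\in\sA$, a continuous map $c\colon G\to\sA$ and a continuous unital homomorphism $M\colon C^\infty(S)\to\sA$, such that:
\begin{enumerate}
\item[(M1)] $c(gg')=c(g)\alpha_g(c(g'))$, and $c=1$ on $K$;
\item[(M2)] $c(g)\alpha_g(J)c(g)^*=J$ and $c(g)\alpha_g(M(a))=M(ga)c(g)$;
\item[(M3)] $\big\|\int_{B(o,R)}M(\chi_w)c(g_w)c(g_w)^*M(\chi_w)^*dw\big\|\le CR$ for all $R\ge1$.
\end{enumerate}
\end{defi}

Let $\sK$ denote the compact operators on $L^2(S)$. By~\eqref{eq:rho} and Lemmas~\ref{lem:compact} and~\ref{lem:row}, each $t$ defines a model with $\sA=C(S)+\sK$ and $\alpha=\operatorname{Ad}\upsilon$. Note that $\|a\|_\infty\le\|a+k\|$ for $k\in\sK$.

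\begin{defi}
A \emph{realization} of a model consists, for each $\nu$, of a group $\Gamma<\Isom(X)$, an algebra $\sB$ with a $\Gamma$-action, and unital $*$-preserving linear maps $\Theta_\fhi\colon\sA\to\sB$ of norm at most $3$, one for each frame. We require that $\Theta_\fhi(A)$ be norm-continuous in $\fhi$, that $\Theta_\fhi(J)^2=1$, and that $\Theta_{\gamma\fhi k}=\gamma\circ\Theta_\fhi\circ\alpha_k$ for $\gamma\in\Gamma$ and $k\in K$. Finally, for all $A,A'\in\sA$:
\begin{enumerate}
\item[(R1)] $\Theta_\fhi(A)\Theta_\fhi(A')=\Theta_\fhi(AA')+o(1)$;
\item[(R2)] $\Theta_\psi(A)=\Theta_\fhi(\alpha_g(A))+o(1)$, where $g=g(\fhi,\psi)$.
\end{enumerate}
\end{defi}

The norm bound makes (R1) and (R2) uniform on compact subsets of $\sA$. For a frame $\fhi$ at $x$, put
$$M_\fhi=\Theta_\fhi\circ M,\qquad J_x=\Theta_\fhi(J),\qquad \tau^0_{xy}=\Theta_\fhi(c(g))\ \text{ where }\exp_\fhi(go)=y.$$
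By (M1), (M2) and $K$-equivariance, $J_x$ and $\tau^0_{xy}$ do not depend on the choices made.

\begin{main}\label{thm:flat}
Given a realization of a model, there is for all large $\nu$ a norm-continuous $\Gamma$-equivariant map $\tau$ from $X\times X$ to the invertible elements of $\sB$ such that
$$\tau_{xy}\tau_{yz}=\tau_{xz},\qquad\tau_{xy}J_y\tau_{xy}^*=J_x,\qquad\tau_{xy}=\tau^0_{xy}+o(1).$$
\end{main}

The rest of this section proves the theorem.

\subsection{Approximate identities}
For $g=g(\fhi,\psi)$, conditions (R1) and (R2) give $\tau^0_{xy}\Theta_\psi(A)=\Theta_\fhi(c(g)\alpha_g(A))+o(1)$. With (M1), (M2) and~\eqref{eq:charts}, this yields
\begin{equation}\label{eq:approx}
\begin{gathered}
\tau^0_{xy}\tau^0_{yz}=\tau^0_{xz}+o(1),\qquad \tau^0_{xy}J_y(\tau^0_{xy})^*=J_x+o(1),\\
\tau^0_{xy}M_\psi(a)=M_\fhi(ga)\tau^0_{xy}+o(1).
\end{gathered}
\end{equation}
As $\tau^0_{xx}=1$, the element $\tau^0_{xy}$ has inverse $\tau^0_{yx}+o(1)$.

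Expand $F\in C^\infty(S\times S)$ as $\sum F_{ij}Y_i\otimes Y_j$ in an orthonormal basis of real spherical harmonics. For $E\in\sB$ set
$$F\star_\fhi E=\sum_{i,j}F_{ij}\,M_\fhi(Y_i)\,E\,M_\fhi(Y_j)^*.$$
The coefficients decay rapidly, while $\|M(Y_i)\|$ grows at most polynomially. So there are $C$ and $N$, depending only on the model, with
\begin{equation}\label{eq:star}
\|F\star_\fhi E\|\le C\|F\|_{C^N}\|E\|.
\end{equation}
Moreover $(a\otimes b)\star_\fhi E=M_\fhi(a)EM_\fhi(b)^*$; in particular $1\star_\fhi E=E$. Let $a$ and $F$ range over bounded subsets of $C^\infty$, and let $P=\tau^0_{xy}+o(1)$. Then
\begin{align}
P(F\star_\psi E)P^*&=(gF)\star_\fhi(PEP^*)+o(1)\|E\|,\label{eq:move}\\
\big((a\otimes a)F\big)\star_\fhi E&=M_\fhi(a)(F\star_\fhi E)M_\fhi(a)^*+o(1)\|E\|.\label{eq:cut}
\end{align}
Indeed, both identities hold for each $F=Y_i\otimes Y_j$ by~\eqref{eq:approx} and (R1), and the tails of the series are uniformly small.

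\medskip
A \emph{connection} is a norm-continuous $\Gamma$-equivariant family of invertible elements $\tau_{xy}\in\sB$, defined for $d(x,y)\le1$, with $\tau_{xy}J_y\tau_{xy}^*=J_x$. We compare connections in the supremum norm. The \emph{curvature} of $\tau$ is
$$\delta(\tau)=\sup\big\{\|\tau_{xy}\tau_{yz}\tau_{xz}^{-1}-1\|:\operatorname{diam}\{x,y,z\}\le1\big\}.$$

There is a connection $\tau^1=\tau^0+o(1)$. Indeed, $Q=\tau^0_{xy}J_y(\tau^0_{xy})^*J_x$ is $1+o(1)$ and satisfies $J_xQ^*=QJ_x$. We can therefore take $\tau^1_{xy}=Q^{-1/2}\tau^0_{xy}$, where $Q^{-1/2}$ is given by the binomial series. By~\eqref{eq:approx}, any sequence of connections $\tau=\tau^0+o(1)$ has $\delta(\tau)=o(1)$.

\begin{lemma}\label{lem:loop}
Let $\tau$ be a connection with $\|\tau_{xy}^{\pm1}\|\le C_0$. If $x_0,\dots,x_k=x_0$ is a chain with steps at most $1$, then $\|\tau_{x_0x_1}\cdots\tau_{x_{k-1}x_k}-1\|\le C(k,C_0)\,\delta(\tau)$.
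\end{lemma}

\begin{proof}
Inserting or deleting a vertex within a triple of diameter at most $1$ changes the product by $O(\delta(\tau))$. First insert midpoints, so that the steps are at most $1/2$. Then contract the chain to $x_0$ along geodesics, in stages which move each vertex by at most $1/2$. The steps remain at most $1/2$ by convexity of the distance. Hence two consecutive stages are joined by a ladder of triples of diameter at most $1$. The total number of moves is bounded in terms of $k$. Finally, $\|\tau_{x_0x_0}-1\|\le\delta(\tau)$.
\end{proof}

\subsection{Halving the curvature}

\begin{prop}\label{prop:step}
There is $C_1$, depending only on the model, with the following property. Let $\tau=\tau^0+o(1)$ be any sequence of connections. For large $\nu$, there is a connection $\tau'$ with $\|\tau'-\tau\|\le C_1\delta(\tau)$ and $\delta(\tau')\le\delta(\tau)/2$.
\end{prop}

\begin{proof}
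Write $\delta=\delta(\tau)$, which we may assume positive, and write $o(\delta)$ for $o(1)\delta$. We use Proposition~\ref{prop:kernels} with a value of $h$ depending only on the model, to be chosen at the end. Put $R=R_h$. The symbols $O$ and $o$ may depend on $h$, but the constants denoted by $C$ do not.

\smallskip
\emph{Step 1: a local gauge.} For $d(x,u)\le R+2$, cut $[x,u]$ into $\lceil R\rceil+2$ equal pieces, and let $P_{xu}$ be the product of $\tau$ along them. This is continuous in $(x,u)$. We have $P_{xu}J_uP_{xu}^*=J_x$ and $P_{xu}=\tau^0_{xu}+o(1)$. If $d(x,u)\le1$, then $P_{xu}=\tau_{xu}+O(\delta)$. For $u,v\in B(x,R+2)$ with $d(u,v)\le1$, set
$$b_x(u,v)=(P_{xu}\tau_{uv}P_{xv}^{-1}-1)J_x.$$
By Lemma~\ref{lem:loop}, $b_x=O(\delta)$. We write
\begin{align*}
\partial b(w,u,v)&=b(w,u)+b(u,v)-b(w,v),\\
E(w,u,v)&=(\tau_{wu}\tau_{uv}\tau_{wv}^{-1}-1)J_w,
\end{align*}
so that $\|E\|\le\delta$. Expanding products to first order gives, modulo $O(\delta^2)$,
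\begin{gather}
b_x^*\equiv-b_x,\qquad \partial b_x(w,u,v)\equiv P_{xw}E(w,u,v)P_{xw}^*,\label{eq:db}\\
P_{xy}b_y(u,v)P_{xy}^*\equiv b_x(u,v)+f(u)-f(v).\label{eq:gauge}
\end{gather}
In the last line, $d(x,y)\le1$, the points $u,v$ lie in $B(y,R)$, and
$$f(u)=(P_{xy}P_{yu}P_{xu}^{-1}-1)J_x=O(\delta).$$

\smallskip
\emph{Step 2: a linear operator.} Let $\mu_y$ be the probability measure on $X$ with density proportional to $\kappa_0(d(y,\cdot))$. Fix a frame $\fhi$ at $x$ and write $\bar y=\exp_\fhi^{-1}y$. Let $y,z\in B(x,1)$ satisfy $d(y,z)\le1$. For a continuous $\sB$-valued function $b$ on pairs, define
\begin{multline*}
L^\fhi_{yz}(b)=b(y,z)+\int b(z,v)\,d\mu_z(v)-\int b(y,v)\,d\mu_y(v)\\
-\iint F_{\bar y\bar z}(u,v)\star_\fhi b(\exp_\fhi u,\exp_\fhi v)\,du\,dv .
\end{multline*}
We need two properties of this operator.

First, let $b(u,v)=f(v)-f(u)$. The first three terms add up to $\mu_z(f)-\mu_y(f)$. By Proposition~\ref{prop:kernels}(2), the double integral is
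$$\int\big(\kappa_v(\bar z)-\kappa_v(\bar y)\big)f(\exp_\fhi v)\,dv.$$
Since $\exp_\fhi$ is almost isometric, it maps $\kappa_v(\bar y)\,dv$ to a measure within $o(1)$ of $\mu_y$ in total variation, and likewise for $z$. Hence
\begin{equation}\label{eq:kill}
L^\fhi_{yz}(b)=o(1)\|f\|_\infty .
\end{equation}

Second, if $\psi$ is a frame at $y$, then
\begin{equation}\label{eq:change}
P_{xy}L^\psi_{yz}(b)P_{xy}^*=L^\fhi_{yz}(P_{xy}\,b\,P_{xy}^*)+o(1)\|b\|_\infty .
\end{equation}
Only the double integral needs checking. Let $g=g(\fhi,\psi)$. By~\eqref{eq:move} and equivariance, conjugation by $P_{xy}$ turns $\star_\psi$ into $\star_\fhi$, and turns the kernel into $F_{\bar y,z'}(gu,gv)$. Here $z'=g\exp_\psi^{-1}z$ is $o(1)$-close to $\bar z$. Now change both variables by $\exp_\fhi^{-1}\exp_\psi$. This map has Jacobian $1+o(1)$ and is $o(1)$-close to $g$. The kernel is uniformly continuous with values in $C^N$, so~\eqref{eq:change} follows from~\eqref{eq:star}. No modulus of continuity of $b$ is used.

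Combining~\eqref{eq:gauge}, \eqref{eq:kill} and~\eqref{eq:change}, we obtain
\begin{equation}\label{eq:same}
P_{xy}L^\psi_{yz}(b_y)P_{xy}^*=L^\fhi_{yz}(b_x)+o(\delta).
\end{equation}

\smallskip
\emph{Step 3: the correction.} Let $\sk A=(A-A^*)/2$. For a frame $\fhi$ at $x$, define
$$Z_{xy}=\sk\big(L^\fhi_{xy}(b_x)\big)J_x,\qquad\tau'_{xy}=e^{-Z_{xy}}\tau_{xy}.$$
By $K$-equivariance, $Z_{xy}$ does not depend on $\fhi$. It is continuous and $\Gamma$-equivariant, and $Z_{xy}J_x+J_xZ_{xy}^*=0$. Thus $\tau'$ is a connection, and $\|\tau'-\tau\|=O(\delta)$.

Let $\{x,y,z\}$ have diameter at most $1$. Modulo $O(\delta^2)$,
$$\big(\tau'_{xy}\tau'_{yz}(\tau'_{xz})^{-1}-1\big)J_x\equiv E(x,y,z)-\big(Z_{xy}+\tau_{xy}Z_{yz}\tau_{xy}^{-1}-Z_{xz}\big)J_x .$$
We have $\tau_{xy}^{-1}J_x=J_y\tau_{xy}^*$. By~\eqref{eq:db} and~\eqref{eq:same}, the right hand side is therefore
$$\sk\Big(\partial b_x(x,y,z)-L^\fhi_{xy}(b_x)-L^\fhi_{yz}(b_x)+L^\fhi_{xz}(b_x)\Big)+o(\delta).$$
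All terms in the bracket cancel except the double integrals. By Proposition~\ref{prop:kernels}(3), these add up to
$$\Sigma=\iiint F_{o\bar y\bar z}(w,u,v)\star_\fhi\partial b_x(w,u,v)\,dw\,du\,dv .$$
Here and below, points of $\HH$ are identified with their images under $\exp_\fhi$. It remains to prove $\|\Sigma\|\le\delta/4+o(\delta)$.

\smallskip
\emph{Step 4: the estimate.} Write the integrand of $\Sigma$ as $P_{xw}E'(w,u,v)P_{xw}^*$, and abbreviate $F=F_{o\bar y\bar z}(w,u,v)$. Let $\psi$ be a frame at $w$ and $g=g(\fhi,\psi)$, so that $go=w$. By~\eqref{eq:db} and~\eqref{eq:move},
$$E'(w,u,v)=(g^{-1}F)\star_\psi E(w,u,v)+o(\delta).$$
By~\eqref{eq:star} and Proposition~\ref{prop:kernels}(4), its norm is at most $Ch^{1/4}\delta+o(\delta)$. The same kind of bound holds for $E''(w)=\iint E'(w,u,v)\,du\,dv$, since $u$ and $v$ stay within $1/5$ of $w$.

Now use $F=(\chi_w\otimes\chi_w)F$ and~\eqref{eq:cut}. With $A_w=M_\fhi(\chi_w)P_{xw}$, we get
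$$\Sigma=\int_{B(o,R)}A_wE''(w)A_w^*\,dw+o(\delta).$$
The Cauchy--Schwarz inequality bounds the norm of this integral by
$$\sup_w\|E''(w)\|\cdot\Big\|\int_{B(o,R)} A_wA_w^*\,dw\Big\|.$$
By (R1), $A_w=\Theta_\fhi(M(\chi_w)c(g_w))+o(1)$. Thus, up to $o(1)$, the last integral is the image under $\Theta_\fhi$ of the element in (M3). Altogether,
$$\|\Sigma\|\le Ch^{1/4}R_h\,\delta+o(\delta).$$
Since $R_h$ grows like $\log(1/h)$, we can choose $h$ with $Ch^{1/4}R_h\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
There are $r>0$ and $\nu_0$ such that the conclusion of Proposition~\ref{prop:step} holds for all $\nu\ge\nu_0$ and all connections within $r$ of $\tau^0$. Otherwise, a sequence of counterexamples would contradict that proposition, applied to a subsequence of the realization.

For large $\nu$ we have $\|\tau^1-\tau^0\|+2C_1\delta(\tau^1)<r$. Starting from $\tau^1$, we can thus apply the correction indefinitely. The iterates converge uniformly to a connection $\tau$ of curvature zero, with $\|\tau-\tau^1\|\le2C_1\delta(\tau^1)=o(1)$. By Lemma~\ref{lem:loop}, the product of $\tau$ along a chain depends only on its endpoints. This extends $\tau$ to $X\times X$. By~\eqref{eq:approx}, we still have $\tau_{xy}=\tau^0_{xy}+o(1)$ at bounded distances.
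\end{proof}

\section{Actions on hyperbolic spaces and convex hulls}\label{sec:main}

We keep the sequence $X=X_\nu$ and construct a realization over it. The Sobolev spaces of the unit spheres $S_xX$ cannot be used directly, since a small rotation is not close to the identity in operator norm. Instead, we use a Hilbert space on which $\Isom(X)$ already acts, and transplant only compact operators.

\subsection{A realization on the frame bundle}\label{sec:real}
Let $\sH$ be the $L^2$-space of the frame bundle of $X$, with respect to the volume of $X$ and the invariant probability measures on the fibers. Let $U$ be the natural representation of $\Isom(X)$ on $\sH$. For a frame $v$, let $v^+\in\partial X$ be the endpoint of the ray tangent to its first vector.

Let $\fhi$ be a frame at $x$. For $p\in X\cup\partial X$ different from $x$, let $\theta_\fhi(p)\in S$ be the direction of $p$, read in $\fhi$. For $a\in C(S)$, let $m_\fhi(a)$ be the multiplication by $a(\theta_\fhi(v^+))$ on $\sH$. Let $j_x(p)$ be the density of the volume in polar coordinates at $x$, relative to $dr\,d\xi$. Put $r_\nu=\min(\nu,\epsilon_\nu^{-1/2})$, so that $r_\nu\to\infty$ and $\epsilon_\nu r_\nu\to0$. We define an isometry $V_\fhi\colon L^2(S)\to\sH$ as follows: for a frame $v$ at $p$,
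$$V_\fhi f(v)=\begin{cases}f(\theta_\fhi(p))\,\big(r_\nu j_x(p)\big)^{-1/2}&\text{if }r_\nu\le d(x,p)\le2r_\nu,\\0&\text{otherwise.}\end{cases}$$
Both $m_\fhi(a)$ and $V_\fhi f$ are norm-continuous in $\fhi$. For the former, this is because $\partial X$ is compact. For the latter, use dominated convergence when $f$ is continuous, and then density.

\begin{lemma}\label{lem:V}
Let $\fhi,\psi$ be frames at $x,y$ and $g=g(\fhi,\psi)$. For $a\in C(S)$ and $f\in L^2(S)$:
\begin{enumerate}
\item $m_\psi(a)=m_\fhi(ga)+o(1)$;
\item $m_\fhi(a)V_\fhi=V_\fhi\, a+o(1)$;
\item $V_\psi f=V_\fhi\upsilon(g)f+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the curvature is at most $-1$, a unit speed curve at distance $r$ from $x$ is seen from $x$ with angular speed at most $1/\sinh r$.

Let $p\in X\cup\partial X$ satisfy $d(y,p)\ge r_\nu/2$. Fix a large $r$, and let $p'$ be the point of $[y,p]$ at distance $r$ from $y$. Integrating the angular speed gives $\theta_\fhi(p)=\theta_\fhi(p')+O(e^{-r})$. The same estimate in $\HH$, together with~\eqref{eq:charts}, gives $\theta_\fhi(p')=g\theta_\psi(p)+O(e^{-r})+o(1)$. Since $r$ is arbitrary,
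\begin{equation}\label{eq:theta}
\theta_\fhi(p)=g\theta_\psi(p)+o(1).
\end{equation}
This proves~(1).

Next, let $d(x,p)\ge r_\nu$. Suppose that the first vector of a frame $v$ at $p$ makes an angle at least $\omega>0$ with $[p,x]$. By comparison with $\mathbf H^2$, at time $\sigma$ the corresponding ray is at distance at least $d(x,p)+\sigma-C_\omega$ from $x$. Hence $\theta_\fhi(v^+)=\theta_\fhi(p)+o(1)$. The proportion of the other frames at $p$ tends to $0$ with $\omega$. So the mean of $|a(\theta_\fhi(v^+))-a(\theta_\fhi(p))|^2$ over the fiber at $p$ is $o(1)$, uniformly in $p$. This proves~(2).

For~(3) we may assume that $f$ is continuous. Let $r_\nu/2\le d(x,p)\le3r_\nu$. Since $\epsilon_\nu r_\nu\to0$, Rauch's theorem gives
$$j_x(p)=(1+o(1))\,C_ne^{m\,d(x,p)},$$
and likewise for $y$. Compare the hinge at $x$ with endpoints $y,p$ to hinges in curvature $-1$ and $-1-\epsilon_\nu$. The law of cosines gives
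$$d(y,p)-d(x,p)=\log\frac{[\xi,go]}{[\xi,o]}+o(1),\qquad\xi=\theta_\fhi(p).$$
With~\eqref{eq:theta}, this shows that $V_\psi f-V_\fhi\upsilon(g)f$ is pointwise $o(1)(r_\nu j_x)^{-1/2}$ over the intersection of the two shells. Their symmetric difference contributes $O(1/r_\nu)$ to the squared norm.
\end{proof}

For $a\in C(S)$ and $k\in\sK$, define
$$\Theta_\fhi(a+k)=m_\fhi(a)+V_\fhi kV_\fhi^*.$$
This map is unital and $*$-preserving, and has norm at most $3$. It is equivariant under $\Isom(X)$ and $K$. Lemma~\ref{lem:V}(2) and its adjoint give (R1). Approximating $k$ by operators of finite rank, we obtain continuity in $\fhi$, and also (R2) from Lemma~\ref{lem:V}(1) and~(3).

Now take $0<t<1$ and real scalars. The unit vector $\one_x=V_\fhi\one$ depends only on $x$. The operator $J_x$ is $1$ on $\R\one_x$ and $-1$ on its orthogonal. We have therefore a realization, with $\Gamma=\Isom(X)$ and $\sB$ the algebra of all bounded operators on $\sH$. By Lemma~\ref{lem:V}(3),
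\begin{equation}\label{eq:coef}
\langle\tau^0_{xy}\one_y,\one_x\rangle=\langle c(g)\upsilon(g)\one,\one\rangle+o(1)=I_t(d(x,y))+o(1).
\end{equation}

\subsection{The action and its geometric properties}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove the conclusion for $X_\nu$ with $\nu$ large, for an arbitrary sequence as above and with $D$ depending only on $t$ and $\beta$. Let $\tau$ be given by Theorem~\ref{thm:flat}. Since $\tau_{xy}$ is invertible, we also have $\tau_{xy}^*J_x\tau_{xy}=J_y$.

Fix $x_0\in X$. The form $B=\langle J_{x_0}\cdot,\cdot\rangle$ has index one. We take for $\HHI$ the sheet of $\{B(v,v)=1\}$ containing $\one_{x_0}$, with the distance given by $\cosh d=B$. Define
$$f(x)=\tau_{x_0x}\one_x,\qquad\rho(\gamma)=\tau_{x_0,\gamma x_0}U(\gamma).$$
The map $f$ is continuous and $B(f(x),f(x))=1$. As $X$ is connected, $f$ ranges in $\HHI$. The properties of $\tau$ show that $\rho$ is a strongly continuous representation of $\Isom(X)$ which preserves $B$, and that $\rho(\gamma)f(x)=f(\gamma x)$. Moreover, by~\eqref{eq:coef},
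$$\cosh d(f(x),f(y))=\langle\tau_{xy}\one_y,\one_x\rangle=I_t(d(x,y))+o(1).$$
Fix $l>0$. By~\eqref{eq:I}, for $\nu$ large we have
\begin{equation}\label{eq:local}
\big|d(f(x),f(y))-t\,d(x,y)\big|\le2\qquad\text{whenever }d(x,y)\le2l.
\end{equation}

We pass from local to global in the usual way. Let $\delta_0$ be a constant for the four-point hyperbolicity inequality in $\HHI$, and choose $l$ with $\beta l\ge8+2\delta_0$. Consider points spaced by $l$ along a geodesic of $X$, with images $y_0,y_1,\dots$. By~\eqref{eq:local}, the Gromov products satisfy $(y_{i-1}|y_{i+1})_{y_i}\le3$.

We claim that $(y_0|y_{i+1})_{y_i}\le3+\delta_0$ for all $i$. If this holds for $i-1$, then
$$(y_0|y_{i-1})_{y_i}\ge tl-2-(3+\delta_0)>3+\delta_0,$$
and hyperbolicity gives the claim for $i$. It follows that
$$k(tl-8-2\delta_0)\le d(y_0,y_k)\le k(tl+2).$$
Together with~\eqref{eq:local}, this proves~(1).

For~(2) we follow~\cite[\S4.1]{MP}. The continuous quasi-isometric embedding $f$ extends continuously to the compact space $X\cup\partial X$. Thus $f(X)$ is relatively norm-compact in the closed unit ball of the Klein model. By Mazur's theorem, the closed convex hull of a compact subset of a Banach space is compact. Hence the closed convex hull of $f(X)$ in $\HHI$ is proper.

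Finally, each point of the convex hull of a subset of $\HHI$ lies within $\log(1+\sqrt2)$ of a segment joining two points of that subset (see the introduction of~\cite{DS}). By the Morse lemma, segments joining points of $f(X)$ stay at bounded distance from $f(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:T} and Theorem~\ref{thm:short}]
In the Klein model, the kernel $k(p,q)=-\log(1-\langle p,q\rangle)$ is of positive type, as its power series shows. Since
$$\log\cosh d(p,q)=\tfrac12k(p,p)+\tfrac12k(q,q)-k(p,q),$$
the continuous function $\gamma\mapsto\log\cosh d(f(x_0),f(\gamma x_0))$ is conditionally of negative type on $\Isom(X)$. It is proper by Theorem~\ref{thm:main}(1), which gives the Haagerup property. Such a function is bounded on a Kazhdan group~\cite{BHV}. So a Kazhdan group has bounded orbits in $X$, and hence a fixed point.

For Theorem~\ref{thm:short}, take $t=1/2$ and $\beta=1/4$, and let $X$ be the universal cover. The fundamental group is discrete in $\Isom(X)$ and acts freely, which gives the first two statements. If it is cocompact, then it acts properly and cocompactly on the convex set of Theorem~\ref{thm:main}(2).
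\end{proof}

\section{Further results: the lifting property}\label{sec:LP}

A unital $C^*$-algebra has the \emph{lifting property} if every unital completely positive (u.c.p.) map from it to a quotient $C^*$-algebra has a u.c.p.\ lift. We use two known results. The algebra $B=C^*(F_\infty)$ has this property~\cite{Kir}. Also, the liftable u.c.p.\ maps from a separable $C^*$-algebra to a given quotient form a closed set for pointwise norm convergence~\cite{Arv}.

The idea is to let the parameter $t$ be an operator. It takes the tempered value $-m/2$, where there is nothing to lift, on the part of $B$ in which the relations of $\Gamma$ fail. Quasi-central approximate units are used in a similar way in~\cite{CH,ES}.

\begin{proof}[Proof of Theorem~\ref{thm:LP}]
Choose a surjection $q\colon B\to C^*(\Gamma)$, with kernel $\sI$, such that each $\gamma\in\Gamma$ has a unitary lift $\widetilde\gamma\in B$. It suffices to lift the identity of $C^*(\Gamma)$ through $q$. Fix $t\in(-m/2,0)$. We shall construct u.c.p.\ maps $\Psi_\nu\colon C^*(\Gamma)\to B$ with
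\begin{equation}\label{eq:goal}
q\Psi_\nu(\gamma)\longrightarrow I_t(d(o,\gamma o))\,\gamma\qquad(\gamma\in\Gamma).
\end{equation}
Since $I_t\to1$ pointwise as $t\to0$, Arveson's theorem then completes the proof.

\smallskip
\emph{The model.} Parametrize $[-m/2,t]$ affinely by $[0,1]$. Let $\sA=C(S)+C_0((0,1],\sK)$, an algebra of paths in $C(S)+\sK$, with complex scalars. Let $J=1$ and $\alpha=\operatorname{Ad}\upsilon$. Let $c(g)$ and $M(a)$ be the paths formed by the operators of Section~\ref{sec:model}. By~\eqref{eq:rho} and Lemmas~\ref{lem:compact} and~\ref{lem:row}, this is a model.

\smallskip
\emph{The realization.} Take $X_\nu=\HH$ for all $\nu$. Frames are then elements of $G$, and $g(\fhi,\psi)=\fhi^{-1}\psi$. We use $\sH$, $U$, $m_\fhi$ and $V_\fhi$ from Section~\ref{sec:real}, with $r_\nu=\nu$. Represent $B$ faithfully on a Hilbert space $H$. Let $\sB$ be the spatial tensor product of the bounded operators on $\sH$ with $B$, on which $\Gamma$ acts by $\operatorname{Ad}(U\otimes1)$.

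Choose a Borel fundamental domain $\mathcal D$ for $\Gamma$ in $G$ whose translates form a locally finite family. Define unitaries on $\sH\otimes H$, and isometries, by
$$Z_\gamma=\sum_{\sigma\in\Gamma}\one_{\sigma\mathcal D}\otimes\widetilde{\sigma^{-1}\gamma},\qquad W_{\fhi,\gamma}=Z_\gamma(V_\fhi\otimes1).$$
Only finitely many $\sigma$ contribute to $W_{\fhi,\gamma}$, and $(U(\gamma')\otimes1)W_{\fhi,\gamma}=W_{\gamma'\fhi,\gamma'\gamma}$.

Choose a continuous function $\zeta\ge0$ on $\HH$ whose $\Gamma$-translates form a locally finite partition of unity. Put $\omega(x)=\max(0,1-d(x,\Gamma o)/\nu)$. Let $e=e_\nu\in B$ satisfy $0\le e\le1$ and $q(e)=1$; it will be chosen below. For a frame $\fhi$ at $x$, define
$$\Theta_\fhi(a+k)=m_\fhi(a)\otimes1+\sum_{\gamma\in\Gamma}\zeta(\gamma^{-1}x)\,W_{\fhi,\gamma}\,k(\omega(x)e)\,W_{\fhi,\gamma}^*,$$
where $k(\omega(x)e)\in\sK\otimes B$ is given by functional calculus. All the requirements on a realization are immediate, except (R1) and (R2).

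For fixed $\nu$ and $x\in B(o,2\nu)$, only finitely many $\gamma$ and $\sigma$ occur in this formula. For each of them, $\widetilde{\sigma^{-1}\gamma}-\widetilde{\sigma^{-1}}\,\widetilde\gamma\in\sI$. Let $1-e$ run through an approximate unit of $\sI$ which is quasi-central in $B$~\cite{Arv}. For $f\in C_0((0,1])$, the element $f(re)$ asymptotically commutes with each element of $B$ and asymptotically annihilates each element of $\sI$, uniformly in $r\in[0,1]$. This is checked on polynomials without constant term. Consequently,
$$W_{\fhi,\gamma}\,k(re)\,W_{\fhi,\gamma}^*-W_{\fhi,1}\,k(re)\,W_{\fhi,1}^*\longrightarrow0,$$
uniformly for $x\in B(o,2\nu)$ and $r\in[0,1]$. Since $\sA$ is separable, we can choose $e_\nu$ so that for every $a+k\in\sA$,
\begin{equation}\label{eq:Z}
Z_1^*\,\Theta_\fhi(a+k)\,Z_1=m_\fhi(a)\otimes1+(V_\fhi\otimes1)\,k(\omega(x)e)\,(V_\fhi\otimes1)^*+o(1),
\end{equation}
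uniformly for $x\in B(o,2\nu)$. Here we used that $Z_1$ commutes with $m_\fhi(a)\otimes1$.

Let us verify (R1) and (R2) for frames at $x$ and $y$. They are exact if $\omega(x)=\omega(y)=0$, because $k(0)=0$. Otherwise, after a translation by $\Gamma$, both points lie in $B(o,2\nu)$ for $\nu$ large. The two conditions then follow from~\eqref{eq:Z} and Lemma~\ref{lem:V}, since $|\omega(x)-\omega(y)|\le d(x,y)/\nu$.

\smallskip
\emph{Conclusion.} Theorem~\ref{thm:flat} provides a unitary representation $\rho(\gamma)=\tau_{o,\gamma o}(U(\gamma)\otimes1)$ of $\Gamma$ in $\sB$. Let $\Omega\colon H\to\sH\otimes H$ be the isometry $W_{1,1}(\one\otimes\cdot\,)$. It is a finite sum of tensors of vectors of $\sH$ with elements of $B$. Hence $\Psi_\nu(\gamma)=\Omega^*\rho(\gamma)\Omega$ defines a u.c.p.\ map from $C^*(\Gamma)$ to $B$.

Modulo $\sI$ we have $\omega(o)e\equiv1$, and
$$(U(\gamma)\otimes1)W_{1,1}=W_{\gamma,\gamma}\equiv W_{\gamma,1}(1\otimes\widetilde\gamma).$$
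Moreover $\tau_{o,\gamma o}=\Theta_1(c(\gamma))+o(1)$. Let $c_t(\gamma)$ be the endpoint of the path $c(\gamma)$. We obtain
$$q\Psi_\nu(\gamma)=\big\langle\big(1+V_1(c_t(\gamma)-1)V_1^*\big)V_\gamma\one,\,V_1\one\big\rangle\,\gamma+o(1).$$
By Lemma~\ref{lem:V}(3), the scalar converges to $\langle c_t(\gamma)\upsilon(\gamma)\one,\one\rangle=I_t(d(o,\gamma o))$. This proves~\eqref{eq:goal}.
\end{proof}

\end{document}
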